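\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathfrak{o}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\one}{\mathbf{1}}
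\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varpi}

\begin{document}

\title[Central zeros of bounded order]
{Central zeros of bounded order in a family of non-self-dual L-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rational points on elliptic curves produce central zeros of L-functions which
the functional equation does not explain. Bounds for the order of such zeros
along an infinite family have so far depended on the Riemann hypothesis. We
prove unconditionally that there are infinitely many non-self-dual newforms of
weight $2$ whose L-function vanishes at the central point to order $1$ or $2$.
These forms come from elliptic curves $y^2=x^3+D$ over $\Q(\sqrt{-3})$. It follows
that infinitely many elliptic curves over this field, none of them isogenous to
its Galois conjugate, have analytic rank $2$ or $4$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

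Let $f=\sum_n\lambda_f(n)n^{1/2}e^{2\pi inz}$ be a newform of weight $2$, level
$N_f$ and arbitrary character, and let $\bar f$ be the newform with the complex
conjugate coefficients. The function $L(s,f)=\sum_n\lambda_f(n)n^{-s}$ is entire
and satisfies
$$
\Lambda(s,f):=\Big(\frac{\sqrt{N_f}}{2\pi}\Big)^{s}\,\Gamma(s+\tfrac12)\,L(s,f)
=\epsilon_f\,\Lambda(1-s,\bar f),\qquad |\epsilon_f|=1 .
$$
One calls $f$ self-dual if $f=\bar f$. In that case $\epsilon_f=\pm1$, and the sign
$-1$ forces a zero at $s=1/2$. If $f$ is not self-dual, the functional equation
says nothing about the order of vanishing at $s=1/2$.

Zeros forced by the sign are well understood on average. Bump, Friedberg and
Hoffstein \cite{BFH} and Murty and Murty \cite{MM} showed that such a zero is
simple for infinitely many quadratic twists of an elliptic curve. Other central
zeros can be constructed from rational points. In this way Gouv\^ea and Mazur
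\cite{GM} obtained many quadratic twists vanishing to order at least $2$, and
Fearnley, Kisilevsky and Kuwata \cite{FKK} obtained vanishing cubic twists. These
constructions give no upper bound for the order. The families they produce are
thin, so they may lie entirely in the exceptional set of a non-vanishing
theorem for a full twist family, such as those of \cite{CFD,DFDS}.

For the algebraic rank an upper bound is available through descent. Zywina
\cite{Zywina} proved that infinitely many elliptic curves over $\Q$ have rank
exactly $2$. Savoie \cite{Savoie} proved the same over $\Q(i)$ for curves with
$j=1728$ which are not base changes. The analytic problem was taken up by
Naccarato \cite{Nac}. Assuming the Riemann hypothesis for the quadratic twists of
an elliptic curve over $\Q$, he showed that infinitely many of them have
analytic rank $2$ or $4$.

\begin{definition}{\bf (Unforced zeros)}
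A newform $f$ has an \emph{unforced central zero} if either $f$ is not self-dual
and $L(1/2,f)=0$, or $f$ is self-dual and $\ord_{s=1/2}L(s,f)\ge2$.
\end{definition}

Is there a constant $R$ such that infinitely many newforms have an unforced
central zero of order at most $R$? As far as we know, this has not been settled
without a hypothesis on the zeros. We show that $R=2$ is admissible.

\vskip 6pt
Let $\omega=e^{2\pi i/3}$, $K=\Q(\omega)$ and $\cO=\Z[\omega]$, and write $\N$ for
the norm. Let $\cP$ be the set of $n\in\cO$ with $n\equiv1\pmod 3$ and $(n,2)=1$.
Each ideal prime to $6$ has exactly one generator in $\cP$. The letter $\vp$
denotes a prime in $\cP$, $p$ denotes its norm, and $\chi_\vp$ is the sextic
residue symbol modulo $\vp$. For $D\in\cO\setminus\{0\}$, the elliptic curve
$$E_D:\ y^2=x^3+D$$
over $K$ has complex multiplication by $\cO$. Its Hecke character, normalized to
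be unitary, is given by
\begin{equation}\label{eq:psi}
\psi_D(\vp)=\overline{\chi_\vp(4D)}\,\frac{\vp}{|\vp|}\qquad(\vp\nmid D),
\end{equation}
and $L(s+\frac12,E_D/K)=L(s,\psi_D)L(s,\bar\psi_D)$; see \cite[Ch.~18]{IR} and
\cite[\S II.10]{Sil}. There is a newform $f_D$ of weight $2$ with
$L(s,f_D)=L(s,\psi_D)$. Its level is $3\N\ff$, where $\ff$ is the conductor of
$\psi_D$. Since $L(s,\bar\psi_D)=\overline{L(\bar s,\psi_D)}$, we have
\begin{equation}\label{eq:double}
\ord_{s=1}L(s,E_D/K)=2\,\ord_{s=1/2}L(s,f_D).
\end{equation}

We work with the curves which pass through a given integral point. Call a pair
$(a,b)\in\cO^2$ \emph{admissible} if $a\equiv0$ and $b\equiv\omega^2\pmod 2$, and
put
$$D=D(a,b):=b^2-a^3 .$$
Then $D\equiv\omega\pmod 2$ and $(a,b)\in E_D(K)$. Our results are as follows.

\begin{theorem}\label{thm:vanish}
There is a finite set $\mathcal Z\subset K$ with the following property. If
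$(a,b)$ is admissible and $a^3/D\notin\mathcal Z$, then $E_D(K)$ has rank at least
$2$, the curve $E_D$ is not isogenous over $K$ to its Galois conjugate, the form
$f_D$ is not self-dual, and $L(1/2,f_D)=0$.
\end{theorem}

\begin{remark}
The vanishing is the theorem of Coates and Wiles \cite{CW}. The remaining
assertions are routine, and are checked in \S\ref{sec:vanish}.
\end{remark}

The substance of the paper is the upper bound.

\begin{theorem}\label{thm:upper}
Let $\cB\subset\C^2$ be an open ball on whose closure $z_1(z_2^2-z_1^3)$ does not
vanish. For large $X$, the number of admissible pairs with
$(a/X^{1/6},\,b/X^{1/4})\in\cB$ and
$$\ord_{s=1/2}L(s,f_D)\le2$$
is $\gg X^{0.578}$.
\end{theorem}

\begin{remark}
The family has about $X^{5/6}$ members, and their levels are $O(X)$. We know
neither the second moment of the L-functions in this family nor the distribution
of their root numbers. As in Young's work \cite{Young2} on the family of all
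elliptic curves, we use an unbalanced approximate functional equation and
estimate the short dual sum in mean square. We test it against a short piece of
the L-function itself, in the manner of Rudnick and Soundararajan \cite{RS}.

This succeeds as soon as the Dirichlet coefficients can be averaged somewhat
beyond length $X^{2/3}$, which is done in theorem \ref{thm:moment}. For all
elliptic curves over $\Q$, the corresponding barrier in the one-level density was
passed by Young \cite{Young1} under the Riemann hypothesis for Dirichlet
L-functions, and by Baier and Zhao \cite{BZ} without it. From \cite{Young1} we take
the plan of combining Poisson summation, reciprocity and multiplicative
characters. Our complete sums are evaluated by an identity of Duke and Iwaniec
\cite{DI}.
\end{remark}

Theorems \ref{thm:vanish} and \ref{thm:upper} together give the two statements
announced in the abstract.

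\begin{theorem}\label{thm:forms}
There are infinitely many newforms $f$ of weight $2$ which are not self-dual and
satisfy $\ord_{s=1/2}L(s,f)\in\{1,2\}$. The number of them with level at most $X$
is $\gg X^{1/13}$ for large $X$.
\end{theorem}

\begin{theorem}\label{thm:curves}
There are infinitely many isomorphism classes of elliptic curves $E$ over
$K=\Q(\sqrt{-3})$ such that $E$ is not isogenous over $K$ to its Galois conjugate,
$E(K)$ has rank at least $2$, and $\ord_{s=1}L(s,E/K)\in\{2,4\}$.
\end{theorem}

\begin{remark}
The condition on the conjugate is essential. Without it, one could take base
changes of curves over $\Q$ with $j=0$ and analytic rank $1$, whose zero is forced
by the sign. The curves in theorem \ref{thm:curves} are not isogenous to any base
change.

One expects almost all of the zeros in our family to be simple. We do not prove
that infinitely many are: our argument cannot distinguish order $1$ from order
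$2$. It also gives nothing for elliptic curves over $\Q$. We have made no attempt
to optimize the exponent $1/13$.
\end{remark}

\section{Proof of theorem \ref{thm:vanish}}\label{sec:vanish}

\begin{proof}
Over $K(D^{1/6})$, the map $(x,y)\mapsto(x/D^{1/3},y/D^{1/2})$ is an isomorphism from
$E_D$ to $E_1$. By Northcott's theorem, $E_1$ has only finitely many torsion
points of degree at most $6$ over $K$. Let $\mathcal Z$ consist of those cubes of
their $x$-coordinates which lie in $K$. If $a^3/D\notin\mathcal Z$, then $(a,b)$ has
infinite order in $E_D(K)$. This group is an $\cO$-module, so its rank is at least
$2$.

Coates and Wiles \cite[Theorem 1]{CW} proved that if $K$ is imaginary quadratic of
class number one, $E/K$ has complex multiplication by $\cO$, and $E(K)$ is
infinite, then $L(1,E/K)=0$. Hence $L(1/2,f_D)=0$ by \eqref{eq:double}.

Suppose that $f_D=f_{D'}$, or that $E_D$ and $E_{D'}$ are isogenous over $K$. For
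all but finitely many split primes $\vp$, the Euler factors then show that
$\psi_{D'}(\vp)$ is one of the numbers $\psi_D(\vp)$, $\psi_D(\bar\vp)$,
$\overline{\psi_D(\vp)}$. Multiplied by $|\vp|$, the last two generate the ideal
$(\bar\vp)$ rather than $(\vp)$. So $\psi_{D'}(\vp)=\psi_D(\vp)$. By \eqref{eq:psi} and
Chebotarev's theorem, $D/D'$ is a sixth power in $K$.

The conjugate of $E_D$ is $E_{\bar D}$, and \eqref{eq:psi} gives
$\bar f_D=f_{\bar D}$. Since $D/\bar D\equiv\omega^2\pmod2$ is not a cube in
$\cO/2$, the theorem follows.
\end{proof}

\section{Background material for the proof of theorem \ref{thm:upper}}\label{sec:background}

Throughout, $X$ is large and $\ell=\log X$. The letter $\ve$ stands for an
arbitrarily small positive number, not always the same. A quantity is
\emph{negligible} if it is $O(X^{-j})$ for every $j$. Implied constants may depend
on $\ve$, on $\cB$ and on fixed smooth functions.

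\subsection{Poisson summation}
Put $e(z)=\exp\big(2\pi i(z-\bar z)/\sqrt{-3}\big)$. The lattice $\cO$ is self-dual
for the pairing $e(zz')$, and we give it covolume $1$. Fix a smooth function
$\Phi\ge0$ supported in $\cB$ with $\int\Phi=1$, and let
$\widehat\Phi(y_1,y_2)=\int\Phi(z_1,z_2)\,e(-y_1z_1-y_2z_2)$. Define
$$
\E\,\Psi:=\frac{16}{X^{5/6}}\sum_{(a,b)\ \text{admissible}}
\Phi\Big(\frac a{X^{1/6}},\frac b{X^{1/4}}\Big)\Psi(a,b),
\qquad \|\Psi\|_r:=\big(\E|\Psi|^r\big)^{1/r}.
$$
On the support of this average we have $a\neq0$ and $\N D\asymp X$.

For a function $\phi$ on $(\cO/c)^2$, put
$$
\hat\phi(h,k):=\frac1{\N c}\sum_{a,b\bmod c}\phi(a,b)\,e\Big(\frac{ha+kb}c\Big).
$$
The Poisson summation formula reads
\begin{equation}\label{eq:poisson}
\frac1{X^{5/6}}\sum_{a,b\in\cO}\phi(a,b)\,\Phi\Big(\frac a{X^{1/6}},\frac b{X^{1/4}}\Big)
=\frac1{\N c}\sum_{h,k\in\cO}\hat\phi(h,k)\,
\widehat\Phi\Big(\frac{X^{1/6}h}c,\frac{X^{1/4}k}c\Big).
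\end{equation}

\subsection{A modified L-function}
We alter the Euler factors of $L(s,\psi_D)$ at the common divisors of $a$ and $b$.
This will remove an unwanted term from the Fourier transform in lemma
\ref{lem:fourier}. Define a multiplicative function $\lambda=\lambda_{a,b}$ on $\cP$ by
$$
\sum_{i\ge0}\lambda(\vp^i)\,T^i=
\begin{cases}
(1-\psi_D(\vp)T)^{-1},&\text{if }\vp\nmid D,\\
1-\sqrt p\,T,&\text{if }\vp\mid a\text{ and }\vp\mid b,\\
1,&\text{otherwise.}
\end{cases}
$$
Then $\lambda(\vp^i)$ depends only on $(a,b)$ modulo $\vp$. Let $\mathcal S$ be the set
of prime ideals dividing $6D$ at which $\psi_D$ is unramified. The function
\begin{equation}\label{eq:Lmod}
\cL(w):=\sum_{n\in\cP}\frac{\lambda(n)}{\N n^{1/2+w}}
=L(\tfrac12+w,\psi_D)\prod_{\fp\in\mathcal S}\Big(1-\frac{\psi_D(\fp)}{\N\fp^{1/2+w}}\Big)
\prod_{\vp\mid(a,b)}(1-p^{-w})
\end{equation}
is entire, and its order at $w=0$ is at least $\ord_{s=1/2}L(s,f_D)$. Let
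$\bar\cL(w)$ be the series with the conjugate coefficients.

Let $0<\eta<1/10$. Call $(a,b)$ \emph{typical} if the powerful part of $D$ has norm
at most $X^\eta$.

\begin{lemma}\label{lem:FE}
On the support of $\E$ we have $\cL(-w)=X^w\rho(w)\bar\cL(w)$. Here
$\rho=\rho_{a,b}$ is holomorphic for $\Re w\ge0$, $|\rho(0)|=1$, and
$$\rho(w)\ll_\sigma(1+|w|)^{2\Re w}\qquad(0\le\Re w\le\sigma).$$
If $(a,b)$ is typical and $X$ is large in terms of $\eta$, then
$$\rho(z/\ell)-\rho(0)\ll\eta\,|z|^3\qquad(\Re z=1),$$
with an implied constant independent of $\eta$.
\end{lemma}

\begin{proof}
The functional equation of $L(s,f_D)$ gives the identity with
$$
\rho(w)=\epsilon_{f_D}\Big(\frac{3\N\ff}{4\pi^2X}\Big)^{w}\frac{\Gamma(1+w)}{\Gamma(1-w)}
\prod_{\fp\in\mathcal S}\frac{1-\psi_D(\fp)\N\fp^{-1/2+w}}{1-\bar\psi_D(\fp)\N\fp^{-1/2-w}}
\prod_{\vp\mid(a,b)}(-p^{w}).
$$
We have $|1-cu|\le|u-c|$ whenever $0<c<1\le|u|$. Hence the factor at
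$\fp\in\mathcal S$ has absolute value at most $\N\fp^{\Re w}$.

The exponent of $\vp$ in $\ff$ is $0$ if $6$ divides the exponent of $\vp$ in $D$,
and is $1$ otherwise. The exponents of $2$ and $\sqrt{-3}$ in $\ff$ are bounded.
Also $\vp\mid(a,b)$ implies $\vp^2\mid D$. Therefore
$$\N\ff\prod_{\fp\in\mathcal S}\N\fp\prod_{\vp\mid(a,b)}p\ \ll\ \N D\ \ll\ X,$$
and the first bound follows from Stirling's formula.

For a typical pair we have $\N\ff\gg X^{1-\eta}$, and the primes in the two
products divide $6$ times the powerful part of $D$. Hence
$\rho'(w)/\rho(w)\ll\eta\ell+\log(2+|w|)$ for $0\le\Re w\le1/\ell$. Integrating
$\rho'$ from $0$ to $z/\ell$ gives the second bound.
\end{proof}

\subsection{Complete sums}
For $m,n\in\cP$, let $\fm(m,n)$ be the mean value of
$\lambda(m)\overline{\lambda(n)}$ over all $(a,b)$ modulo $mn$. This function is
multiplicative.

\begin{lemma}\label{lem:means}
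We have $\fm(\vp,1)=\fm(1,\vp)=-p^{-1/2}$, $\fm(\vp,\vp)=1$ and
$\fm(\vp^2,1)=\fm(1,\vp^2)=0$. Moreover $|\fm(\vp^i,\vp^j)|\le1$ for all $i,j\geq 0$.
\end{lemma}

\begin{proof}
For $t\not\equiv0\pmod\vp$ put $u_t=\psi_t(\vp)$. The congruence $b^2-a^3\equiv t$ has
$p-\sqrt p\,(u_t+\bar u_t)$ solutions, and $\sum_tu_t^j=0$ for $j=1,2,3$. Summing over
$(a,b)$ modulo $\vp$, and remembering the origin, we get
$$
\sum\lambda(\vp)=-\sqrt p\,(p-1)-\sqrt p,\qquad
\sum|\lambda(\vp)|^2=p(p-1)+p,\qquad
\sum\lambda(\vp^2)=0 .
$$
If $\max(i,j)\ge2$, then $|\lambda(\vp^i)\lambda(\vp^j)|\le1$ at every point.
\end{proof}

Let $\kappa_\vp=\bar\chi_\vp^{\,2}$ be the conjugate of the cubic residue symbol,
and put $\kappa_n=\prod_{\vp\mid n}\kappa_\vp$ for squarefree $n\in\cP$. Inside the
argument of a periodic function, $\bar x$ denotes the inverse of $x$ modulo the
period.

\begin{lemma}\label{lem:fourier}
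Let $\phi=\lambda(\vp)+p^{-1/2}$, regarded as a function on $(\cO/\vp)^2$. Then
$\hat\phi(h,k)=0$ if $\vp\mid k$, and otherwise
$$
\hat\phi(h,k)=\gamma_\vp\,\kappa_\vp(k)\,e\Big(\frac{4h^3\,\overline{27k^2}}{\vp}\Big),
$$
where $|\gamma_\vp|=1$ and $\gamma_\vp$ depends only on $\vp$. The same formula holds
for the complex conjugate of $\phi$, with $\gamma_\vp$ and $\kappa_\vp$ conjugated.
\end{lemma}

\begin{proof}
We work in the field $\cO/\vp$. Write $e_\vp(x)=e(x/\vp)$, $\chi=\bar\chi_\vp$ and
$\kappa=\chi^2$. Let $\tau(\xi)=\sum_{x\ne0}\xi(x)e_\vp(x)$ be the Gauss sum. The
identity of Duke and Iwaniec \cite{DI} states that
\begin{equation}\label{eq:DI}
\sum_xe_\vp(ux^3+vx)=\sum_{y\ne0}\kappa(y/u)\,e_\vp\Big(y-\frac{v^3}{27uy}\Big)\qquad(uv\ne0).
\end{equation}
To verify it, scale $x$ so that $v=1$, multiply by a character $\xi(u)$, and sum
over $u\neq 0$. For trivial $\xi$, both sides give $p$. Otherwise the left side gives
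$\tau(\xi)\tau(\bar\xi^3)$ and the right side gives
$\bar\xi(-27)\tau(\bar\xi\kappa)\tau(\bar\xi\kappa^2)$. These agree by the
Hasse--Davenport product formula.

Now expand $\chi(b^2-a^3)$ in additive characters and evaluate the sum over $b$:
$$
\sum_{a,b}\chi(b^2-a^3)\,e_\vp(ha+kb)=\frac{\tau(\chi^3)}{\tau(\bar\chi)}\,I,
\qquad
I=\sum_{t\ne0}\kappa(t)\,e_\vp\Big(-\frac{k^2}{4t}\Big)\sum_ae_\vp(-ta^3+ha).
$$
If $h\ne0$, then \eqref{eq:DI} gives
$$I=\sum_{y\neq0}\kappa(y)e_\vp(y)\sum_{t\ne0}
e_\vp\Big(\Big(\frac{h^3}{27y}-\frac{k^2}4\Big)\frac1t\Big).$$
If $h=0$, the sum over $a$ equals $\bar\kappa(t)\tau(\kappa)+\kappa(t)\tau(\bar\kappa)$.
In both cases we find
$$
I=p\,\kappa(4k)\,e_\vp\Big(\frac{4h^3}{27k^2}\Big)+\tau(\kappa)\big(p\,\one_{h=k=0}-1\big),
$$
where the first term is to be omitted if $k=0$.

By \eqref{eq:psi}, $\lambda(\vp)$ is a unimodular constant times $\chi(b^2-a^3)$,
minus $\sqrt p\,\one_{a=b=0}$. Its transform is therefore
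$$
\gamma_\vp\,\kappa(k)\,e_\vp\Big(\frac{4h^3}{27k^2}\Big)
+c\,\Big(\one_{h=k=0}-\frac1p\Big)-\frac1{\sqrt p}
$$
for some constant $c$. At $h=k=0$ the transform equals $p\,\fm(\vp,1)=-\sqrt p$. So
$c=-\sqrt p$, and the two constant terms cancel. Adding $p^{-1/2}$ to $\lambda(\vp)$
removes the remaining term at the origin. For the last assertion, note that the
transform of $\bar\phi$ at $(h,k)$ is the conjugate of $\hat\phi(-h,-k)$.
\end{proof}

At prime powers a crude bound will do.

\begin{lemma}\label{lem:crude}
Let $\phi=\lambda(\vp^i)\overline{\lambda(\vp^j)}-\fm(\vp^i,\vp^j)$. Then
$\hat\phi(0,0)=0$, and $|\hat\phi(h,k)|^2\le7p$ for all $(h,k)$.
\end{lemma}

\begin{proof}
By Parseval's formula, $\sum|\hat\phi|^2=\sum|\phi|^2\le2p^2$. The function $\phi$ is
invariant under $(a,b)\mapsto(t^2a,t^3b)$ for $t\neq0$, and hence so is $\hat\phi$. Every
orbit other than the origin has at least $(p-1)/3$ elements, and $p\geq 7$.
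\end{proof}

\subsection{The hybrid large sieve}
For $j\in\Z$ and $t\in\R$, let $\nu_{j,t}(y)=(y/|y|)^j|y|^{it}$. These are the
characters of $\C^\times$. By a character modulo $d$ we mean a character of
$(\cO/d)^\times$, extended by zero.

\begin{lemma}\label{lem:sieve}
Let $\mathcal D$ be a set of moduli such that any two of them have a least common
multiple of norm at most $L$. Let $U\ge1$, and let $c_q$ be complex numbers supported
on $\N q\asymp M$. Then
$$
\sum_\xi\ \sum_{|j|\le U}\int_{-U}^U\Big|\sum_qc_q\,\xi(q)\,\nu_{j,t}(q)\Big|^2dt
\ \ll\ (LU^2+M)\sum_q|c_q|^2,
$$
where $\xi$ runs over the primitive characters whose conductor divides an element
of $\mathcal D$.
\end{lemma}

\begin{proof}
We use Gallagher's argument \cite{Gal}. Let
$\Omega=\{e^{\sigma+i\theta}:|\sigma|,|\theta|\le1/U\}$. The Fourier transform of
$\one_\Omega$ on $\C^\times$ is $\gg U^{-2}$ for $|j|,|t|\le U$. By Plancherel's
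theorem, the left side is
$$
\ll U^4\int_{\C^\times}\sum_\xi\Big|\sum_{q\in y\Omega}c_q\xi(q)\Big|^2d^\times y .
$$
By Gauss sums, the sum over the primitive characters modulo $d'$ is at most the
sum over the reduced fractions $x/d'$ of $|\sum_{q\in y\Omega}c_qe(xq/d')|^2$. The
fractions which occur are $L^{-1/2}$-spaced in $\C/\cO$. The set $y\Omega$ lies in a
disc of radius $O(\sqrt M/U)$. So the large sieve in two dimensions \cite{Hux}
bounds the integrand by $O\big((L+M/U^2)\sum_{q\in y\Omega}|c_q|^2\big)$. Integration
over $y$ gives the lemma.
\end{proof}

\subsection{Large square factors}

\begin{lemma}\label{lem:square}
We have $\E\,\one_{\text{\rm not typical}}\ll_\eta X^{-\eta/10}$.
\end{lemma}

\begin{proof}
If $(a,b)$ is not typical, then $r^2\mid D$ for some odd $r$ with
$\N r\ge X^{\eta/3}$. We count the pairs for which $R\le\N r<2R$.

Suppose first that $R\le X^{0.3}$. Given $a$ and $r$, the congruence
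$b^2\equiv a^3\pmod{r^2}$ has $\ll X^\ve\,\N(\gcd(a,r))^{3/2}$ solutions. The sum of
this quantity over $a\neq0$ is $\ll X^{1/3+\ve}R^{1/2}$. So the number of pairs is
$$
\ll X^{1/3+\ve}R^{3/2}\big(1+X^{1/2}R^{-2}\big)
\ll X^{5/6+\ve}\big(X^{-0.05}+R^{-1/2}\big).
$$

If $R>X^{0.3}$, write $D=cr^2$, so that $0<\N c\ll X^{0.4}$. For fixed $a$ and $c$,
the equation $b^2-cr^2=a^3$ has $O(X^\ve)$ solutions in our range. This is the
divisor bound if $c$ is a square. Otherwise $b+r\sqrt c$ generates one of the
$O(X^\ve)$ ideals of $K(\sqrt c)$ which divide $a^3$. Each such ideal has $O(\ell)$
generators of height $O(\ell)$, because the unit group has rank one and units of
degree at most $4$ and infinite order have height bounded below. The number of
pairs is thus $\ll X^{1/3+0.4+\ve}=X^{5/6-0.1+\ve}$.
\end{proof}

\section{The bilinear moment beyond length $X^{2/3}$}\label{sec:moment}

\begin{theorem}\label{thm:moment}
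Let $(x_1,x_2)$ be either $(0.34,\,0.34)$ or $(0.665,\,0.01)$. Let $\alpha_m,\beta_n$ be
complex numbers of absolute value at most $1$, supported on $m,n\in\cP$ with
$\N m\le X^{x_1}$ and $\N n\le X^{x_2}$. Then
$$
\sum_{m,n}\frac{\alpha_m\beta_n}{\N(mn)^{1/2}}
\Big(\E\,\lambda(m)\overline{\lambda(n)}-\fm(m,n)\Big)\ \ll\ X^{-1/1000}.
$$
\end{theorem}

The proof occupies the whole of this section. We put $Y=X^{x_1+x_2}$.

\subsection{Separating the prime powers}
We have $\lambda(m)\overline{\lambda(n)}=\prod_{\vp\mid mn}\phi_\vp$, where
$\phi_\vp=\lambda(\vp^i)\overline{\lambda(\vp^j)}$ if $\vp^i\,\|\,m$ and $\vp^j\,\|\,n$.
Write $\phi_\vp=\fm(\vp^i,\vp^j)+\phi_\vp^0$ and multiply out. In a given term, consider
the primes at which $\phi^0_\vp$ is chosen. Let $q$ be the product of those which
divide $mn$ exactly once, and $s'$ the product of the others. Write
$$m=m_0m_1,\qquad n=n_0n_1,\qquad m_0n_0=q,\qquad (q,m_1n_1)=1 .$$
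Then $s'^{\,2}\mid m_1n_1$. The term carries the constant factor
$$\mathfrak c=\prod_{\vp\mid m_1n_1,\ \vp\nmid s'}\fm(\vp^i,\vp^j).$$
By lemma \ref{lem:means},
$$
\sum_{m_1,n_1,s'}\frac{|\mathfrak c|}{\N(m_1n_1)^{1/2}}
\ \le\ \prod_{p\le X}\Big(1+O\Big(\frac1p\Big)\Big)\ \ll\ X^\ve .
$$
We may therefore fix $m_1,n_1,s'$ and estimate the sum over $m_0,n_0$ with the weight
$\N q^{-1/2}$.

Put $s=2s'$ and $\sigma=\N s$. Let $\phi_s$ be the function modulo $s$ which equals
$16\prod_{\vp\mid s'}\phi^0_\vp$ on admissible pairs and $0$ elsewhere. By lemma
\ref{lem:crude} and the Chinese remainder theorem,
\begin{equation}\label{eq:phis}
\hat\phi_s(h,k)\ll X^\ve\sigma^{1/2}.
\end{equation}

\subsection{Passing to the dual sum}
We apply \eqref{eq:poisson} to $\phi=\phi_s\prod_{\vp\mid q}\phi_\vp^0$, with modulus
$c=sq$. The frequency $(0,0)$ contributes only when $q=s'=1$, and these terms give
exactly the main term $\fm(m,n)$ of the theorem.

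By lemma \ref{lem:fourier}, the frequencies $(h,0)$ with $h\ne0$ contribute only when
$q=1$. Since $\sigma\ll Y^{1/2}$, their total is
$$\ll X^\ve\sigma^{-1/2}\cdot\frac{\sigma}{X^{1/3}}\ll X^{0.17-1/3+\ve}.$$

Now let $k\ne0$ and put $d=27k^2s$. The Chinese remainder theorem gives
$$
\hat\phi(h,k)=\hat\phi_s(h\bar q,k\bar q)\prod_{\vp\mid q}
\hat\phi^0_\vp\big(h\,\overline{c/\vp},\,k\,\overline{c/\vp}\big).
$$
By lemma \ref{lem:fourier} this vanishes unless $(q,k)=1$. In that case the product
over $\vp\mid q$ equals
$$
\kappa_{m_0}(k)\,\bar\kappa_{n_0}(k)\,e\Big(\frac{4h^3\bar d}q\Big)\cdot
\bar\kappa_{m_0}(n_0)\,\kappa_{n_0}(m_0),
$$
multiplied by a unimodular function of $(m_0,s)$ and a unimodular function of
$(n_0,s)$. Cubic reciprocity gives $\bar\kappa_{m_0}(n_0)\kappa_{n_0}(m_0)=1$. We also
have the elementary reciprocity formula
$$
e\Big(\frac{4h^3\bar d}q\Big)=e\Big(\frac{4h^3}{dq}\Big)\,e\Big(-\frac{4h^3\bar q}d\Big).
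$$

Restrict to dyadic ranges $M_1\le\N m_0<2M_1$ and $M_2\le\N n_0<2M_2$, and put
\begin{equation}\label{eq:sizes}
P=M_1M_2,\qquad C=\sigma P .
\qquad\text{Then}\quad M_i\le X^{x_i}\quad\text{and}\quad\sigma C\ll Y .
\end{equation}
The last bound holds because $s'^{\,2}\mid m_1n_1$. With a negligible error we may
assume that
$$\N h\le H:=CX^{-1/3+\ve},\qquad \N k\le G:=CX^{-1/2+\ve}.$$

Fix a smooth, compactly supported function $V_0$ on $(0,\infty)$ which equals $1$ on
$[1,4]$. On the group $\C^\times\times(\cO/d)^\times$, define
$$
W_k(y,r):=V_0\Big(\frac{|y|^2}P\Big)\sum_{\N h\le H}
\widehat\Phi\Big(\frac{X^{1/6}h}{sy},\frac{X^{1/4}k}{sy}\Big)\,
\hat\phi_s(h\bar r,k\bar r)\;e\Big(\frac{4h^3}{dy}\Big)\,e\Big(-\frac{4h^3\bar r}d\Big).
$$
The quantity to be estimated is $P^{-1/2}C^{-1}\,\cT$, where
\begin{equation}\label{eq:T}
\cT:=\sum_{0<\N k\le G}\ \sum_{\substack{(m_0,n_0)=1\\(m_0n_0,d)=1}}
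\alpha'_{m_0}\,\beta'_{n_0}\,\kappa_{m_0}(k)\,\bar\kappa_{n_0}(k)\,W_k(m_0n_0,m_0n_0).
\end{equation}
Here $\alpha',\beta'$ are bounded by $1$, do not depend on $k$, and are supported on
squarefree elements of $\cP$ in the two dyadic ranges.

\subsection{The mean square of $W_k$}
We use the measure $d^\times y$ on $\C^\times$ and the probability measure on
$(\cO/d)^\times$.

\begin{lemma}\label{lem:energy}
We have $\int|W_k|^2\ll X^\ve\sigma C^{2/3}$.
\end{lemma}

\begin{proof}
Split the sum over $\bar r$ into invertible classes modulo $s$. On each class the
factor $\hat\phi_s(h\bar r,k\bar r)$ does not depend on $r$. By positivity we may let
$\bar r$ run over all residues modulo $d$ in the class, at the cost of a factor
$X^\ve$. Now open the square, with variables $h$ and $h'$.

The sum over $\bar r$ vanishes unless $k^2\mid4(h^3-h'^3)$. After the substitution
$y\mapsto1/y$, the integral over $y$ is the Fourier transform of a smooth bump
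function at scale $P^{-1/2}$. So it is $O(1)$, and it is negligible unless
$\N(h^3-h'^3)\le X^\ve\,\N d\cdot P$. In view of \eqref{eq:phis}, it is enough to show
that there are $O(X^\ve C^{2/3})$ pairs $(h,h')$ of norm at most $H$ with
$$k^2\mid4(h^3-h'^3),\qquad \N(h^3-h'^3)\ll X^\ve\,\N k^2\cdot C .$$

The pairs with $h^3=h'^3$ number $O(1+H)$, which suffices because $C\le X$. For the
other pairs, put $u_i=h-\omega^ih'\ne0$ for $i=0,1,2$, so that $u_0u_1u_2=h^3-h'^3$. We
can write $k^2/\gcd(k^2,4)=g_0g_1g_2$ with $g_i\mid u_i$, and there are $O(X^\ve)$
such factorizations. Put $v_i=u_i/g_i$. Then $\N(v_0v_1v_2)\ll X^\ve C$, so there are
$i\neq j$ with $\N(v_iv_j)\ll X^\ve C^{2/3}$. This leaves $O(X^\ve C^{2/3})$ choices for
$(u_i,u_j)$, and these determine $(h,h')$.
\end{proof}

\subsection{Expansion in multiplicative characters}
Write $k=k^\flat k^\sharp$, where $k^\flat$ is the product of the primes $\vp\nmid s$
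which divide $k$ exactly once. Then $k^\sharp$ is a powerful element times an element
composed of primes dividing $6s$. Hence
\begin{equation}\label{eq:sharp}
\sum_{\N k^\sharp\le G}(\N k^\sharp)^{-1/2}\ll X^\ve .
\end{equation}
We fix $k^\sharp$, and restrict $\N k$ to a dyadic range $[G',2G')$. We also remove the
condition $(m_0,n_0)=1$ by M\"obius inversion, and fix the resulting common divisor
$g\in\cP$ of $m_0$ and $n_0$.

Expand $W_k$ in the characters $\nu_{j,t}(y)\,\xi(r)$, where $\xi$ is a character
modulo $d$. Two observations restrict the characters which occur.

First, $|4h^3/(dy)|\ll X^\ve G/G'$ on the support of $W_k$. By repeated partial
integration, only the characters with $|j|,|t|\le U:=X^{\ve}G/G'$ contribute more than
a negligible amount.

Second, let $\vp\mid k^\flat$, so that $\vp^2\,\|\,d$. The term of $W_k$ with index $h$
depends on $r$ modulo $\vp^2$ only through a factor $e(uh^3\bar r/\vp^2)$, with $u$
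prime to $\vp$. If $\vp\mid h$, this factor is constant. If $\vp\nmid h$, it is
orthogonal to every imprimitive character modulo $\vp^2$. So only the set $\Xi_k$ of
those $\xi$ occurs whose component at each $\vp\mid k^\flat$ is either trivial or
primitive modulo $\vp^2$.

By cubic reciprocity and its supplements, there is a character $\theta_k$ modulo $d$
such that $\kappa_{n}(k)=\theta_k(n)$ for all squarefree $n\in\cP$ prime to $d$. Its
component at each $\vp\mid k^\flat$ has conductor $\vp$. Put
$$
\Sigma_1=\sum_{g\mid m_0}\alpha'_{m_0}\,\xi\theta_k(m_0)\,\nu_{j,t}(m_0),
\qquad
\Sigma_2=\sum_{g\mid n_0}\beta'_{n_0}\,\xi\bar\theta_k(n_0)\,\nu_{j,t}(n_0),
$$
and let $\langle\,\cdot\,\rangle$ denote the operation
$\sum_k\sum_{\xi\in\Xi_k}\sum_{|j|\le U}\int_{-U}^U dt$. There are
$O(G/\N k^\sharp)$ values of $k$. By Cauchy's inequality, Plancherel's theorem and lemma
\ref{lem:energy}, the present part of $\cT$ is
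\begin{equation}\label{eq:cauchy}
\ll X^\ve\Big(\frac{G\,\sigma\,C^{2/3}}{\N k^\sharp}\Big)^{1/2}
\big\langle|\Sigma_1\Sigma_2|^2\big\rangle^{1/2},
\end{equation}
up to a negligible error.

For $\xi\in\Xi_k$, let $\xi^*$ be the primitive character which induces $\xi\theta_k$.
Its conductor is divisible by every prime of $k^\flat$, and all its other prime
factors divide $6sk^\sharp$. This has two consequences.
\begin{itemize}
\item The character $\xi^*$ determines $k^\flat$, hence $k$, and hence $\xi$.
\item We may replace $\xi\theta_k$ by $\xi^*$ in $\Sigma_1$, provided we impose the
condition $(m_0,6sk^\sharp)=1$. This condition does not involve $k^\flat$.
\end{itemize}
The same is true of $\xi\bar\theta_k$ and $\Sigma_2$.

We can now apply lemma \ref{lem:sieve} to the moduli $27k^2s$. Here $L\ll G'^4\sigma$, so
$$LU^2\ll X^\ve R,\qquad\text{where}\quad R:=\sigma C^4X^{-2}.$$
Applying the lemma to $\Sigma_i$ and to $\Sigma_i^2$, and using the divisor bound, we get
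$$
\langle|\Sigma_i|^2\rangle\ll X^\ve(R+M_i)\frac{M_i}{\N g},
\qquad
\langle|\Sigma_i|^4\rangle\ll X^\ve(R+M_i^2)\frac{M_i^2}{\N g^2}.
$$
When $x_1=x_2$, we use Cauchy's inequality and the two fourth moments. When $x_2=0.01$,
we use the second moment of $\Sigma_1$ and the trivial bound $\Sigma_2\ll M_2/\N g$. In
both cases
\begin{equation}\label{eq:Lambda}
\big\langle|\Sigma_1\Sigma_2|^2\big\rangle^{1/2}\ll X^\ve\,\frac{P^{1/2}}{\N g}\,\Theta,
\qquad
\Theta:=\begin{cases}
R^{1/2}+R^{1/4}X^{0.17}+P^{1/2},&\text{if }x_2=0.34,\\
R^{1/2}X^{0.005}+P^{1/2},&\text{if }x_2=0.01 .
\end{cases}
\end{equation}

\subsection{Completion of the proof}
Insert \eqref{eq:Lambda} in \eqref{eq:cauchy}, and sum over $g$, $G'$ and $k^\sharp$
with the help of \eqref{eq:sharp}. This gives
$$
\frac{\cT}{P^{1/2}C}\ \ll\ X^{-1/4+\ve}\,\sigma^{1/2}\,C^{-1/6}\,\Theta .
$$
By \eqref{eq:sizes} we have
\begin{align*}
X^{-1/4}\sigma^{1/2}C^{-1/6}R^{1/2}&=X^{-5/4}\sigma\,C^{11/6}\ \ll\ X^{-5/4}Y^{11/6},\\
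X^{-1/4}\sigma^{1/2}C^{-1/6}R^{1/4}&=X^{-3/4}\sigma^{3/4}C^{5/6}\ \ll\ X^{-3/4}Y^{5/6},\\
X^{-1/4}\sigma^{1/2}C^{-1/6}P^{1/2}&=X^{-1/4}C^{1/3}\ \ll\ X^{-1/4}Y^{1/3}.
\end{align*}
In the first case $Y=X^{0.68}$, and the three terms of $\Theta$ contribute
$X^{-1/300}$, $X^{-1/75}$ and $X^{-7/300}$. In the second case $Y=X^{0.675}$, and the two
terms contribute $X^{-3/400}$ and $X^{-1/40}$. Theorem \ref{thm:moment} follows. \qed

\section{Amplification near the central point}\label{sec:amp}

\subsection{Mean values of smoothed sums}
For a smooth function $F$ on $\R$ which vanishes for large $x$, put
$$
S(F):=\sum_{n\in\cP}\frac{\lambda(n)}{\N n^{1/2}}\,F\Big(\frac{\log\N n}\ell\Big),
\qquad
|F|_7:=\max_{0\le j\le7}\ \max_{|x|\le1}|F^{(j)}(x)| .
$$

\begin{lemma}\label{lem:mean}
There is a constant $c_0>0$ with the following property. Let $(x_1,x_2)$ be as in
theorem \ref{thm:moment}, and suppose that $F_i$ vanishes on $[x_i,\infty)$ for $i=1,2$.
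Then
$$
\E\,S(F_1)\overline{S(F_2)}
=\frac{c_0}\ell\int_0^\infty F_1'(x)\overline{F_2'(x)}\,dx
+O\Big(\frac{|F_1|_7\,|F_2|_7}{\ell^2}\Big).
$$
\end{lemma}

\begin{proof}
By theorem \ref{thm:moment} we may replace $\E\,\lambda(m)\overline{\lambda(n)}$ by
$\fm(m,n)$. The resulting sum is of a kind familiar from sieve theory; compare
\cite[Lemma 4.1]{Poly}. For $\Re u,\Re v>0$, lemma \ref{lem:means} gives
$$
Z(u,v):=\sum_{m,n\in\cP}\frac{\fm(m,n)}{\N m^{1/2+u}\,\N n^{1/2+v}}
=\frac{\zeta_K(1+u+v)}{\zeta_K(1+u)\,\zeta_K(1+v)}\,Z_0(u,v).
$$
Here $Z_0$ is an Euler product which converges absolutely, and is bounded, for
$\Re u,\Re v>-1/20$. At $u=v=0$, the factor of $Z$ at $\vp$ is the mean of
$|\sum_i\lambda(\vp^i)p^{-i/2}|^2$, which is positive. Hence $Z_0(0,0)>0$.

For $\Re z=\Re z'=1$ it follows that
$$
Z\Big(\frac z\ell,\frac{z'}\ell\Big)=\frac{c_0}\ell\,\frac{zz'}{z+z'}
+O\Big(\frac{|zz'|^5}{\ell^2}\Big),
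\qquad c_0:=\frac{Z_0(0,0)}{\operatorname{Res}_{s=1}\zeta_K(s)} .
$$
Indeed, this comes from the Laurent expansion of $\zeta_K$ when $|z|,|z'|\le\delta\ell$
for a small fixed $\delta$, and from the bound $Z\ll\ell^3$ otherwise.

After multiplying $F_i$ by a fixed cutoff which is $1$ on $[0,\infty)$ and $0$ on
$(-\infty,-1]$, Fourier inversion gives
$$F_i(x)=\int_\R A_i(t)\,e^{-(1+it)x}\,dt\quad(x\ge0),
\qquad A_i(t)\ll|F_i|_7\,(1+|t|)^{-7}.$$
Our sum is therefore $\iint A_1(t)\overline{A_2(t')}\,Z(z/\ell,z'/\ell)\,dt\,dt'$, with
$z=1+it$ and $z'=1-it'$. The lemma follows on writing
$1/(z+z')=\int_0^\infty e^{-(z+z')x}dx$.
\end{proof}

\subsection{Choosing the amplifier}
Fix a smooth real function $F_0$ which vanishes on $[0.01,\infty)$, such that
$-1\le F_0'\le0$ on $[0,\infty)$ and $F_0'=-1$ on $[0,0.0099]$. The amplifier is
$$\cA:=S(F_0).$$

\begin{lemma}\label{lem:amp}
We have $\|\cA\|_2^2\le(0.01+o(1))\,c_0/\ell$ and $\|\cA\|_4\ll X^\ve$. On the support of
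$\E$ we have $\cA\ll X^{0.005+\ve}$.
\end{lemma}

\begin{proof}
The first bound is a case of lemma \ref{lem:mean}.

For the second, expand $|\cA|^4$. Each term is periodic in $(a,b)$ with a modulus of
norm $O(X^{0.04})$. By \eqref{eq:poisson}, its average equals its complete mean up to a
negligible error. The sum of the absolute values of these weighted means is bounded by
an Euler product over $p\le X$. In the factor at $\vp$, the terms of total degree $1$
contribute $O(1/p)$ by lemma \ref{lem:means}. In the terms of higher degree, the points
$(a,b)\not\equiv(0,0)$ contribute $O(1/p)$ and the origin contributes $O(p^{-2})$. So the
product is $O(X^\ve)$.

The last bound holds because $|\lambda(n)|\le\N n_1^{1/2}$, where $n_1$ is the product of
the primes dividing all of $n,a,b$, and $a\ne0$ has $O(X^\ve)$ divisors.
\end{proof}

\subsection{An unbalanced approximate functional equation}
Fix a smooth function $V_1:\R\to[0,1]$ which is $1$ for $x\le0.662$ and $0$ for
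$x\ge0.665$. Define
$$F(x):=\int_x^\infty(0.83-u)\,V_1(u)\,du .$$
For $x\le0.662$, the function $F$ coincides with a quadratic polynomial $\Pi$. Put
$$F^*(x):=\Pi(1-x)-F(1-x).$$
Then $F^*$ vanishes for $x\ge0.338$, and $(F^*)'(x)=(x-0.17)\big(1-V_1(1-x)\big)$. We record
the two numerical facts on which the proof rests:
\begin{equation}\label{eq:numbers}
\int_0^\infty F'F_0'\ \ge\ 0.82\cdot0.0099\ >\ 0.0081,
\qquad
\int_0^\infty\big((F^*)'\big)^2\ \le\ \frac{0.34^3}{12}\ <\ 0.0033 .
\end{equation}

For $\Re z>0$ let $\widetilde F(z)=\int_\R F(x)e^{zx}dx$, and define $\widetilde{F^*}$ in the
same way. The third derivatives of $F$ and $F^*$ have compact support, and
$$\widetilde F(z)=-z^{-3}\int_\R F'''(x)\,e^{zx}\,dx,\qquad (F^*)'''(x)=F'''(1-x).$$
So both transforms continue to $\C$, with a pole of order at most $3$ at $z=0$ and no
other pole. They decay rapidly in vertical strips, and
\begin{equation}\label{eq:reflect}
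\widetilde{F^*}(z)=-e^z\,\widetilde F(-z).
\end{equation}
Define
$$\Delta=\Delta(a,b):=\operatorname*{Res}_{z=0}\ \widetilde F(z)\,\cL(z/\ell).$$
The point of this definition is that
\begin{equation}\label{eq:detect}
\Delta\ne0\quad\Longrightarrow\quad\ord_{s=1/2}L(s,f_D)\le2 .
\end{equation}

\begin{lemma}\label{lem:AFE}
We have $\Delta=S(F)+\rho(0)\,\overline{S(F^*)}+\mathcal E$, where
$$\|\mathcal E\|_2\ll\ell^{-1/2},\qquad
\|\mathcal E\,\one_{\text{\rm typical}}\|_2\ll\eta\,\ell^{-1/2}$$
for $X$ large in terms of $\eta$. The implied constants do not depend on $\eta$.
\end{lemma}

\begin{proof}
By Laplace inversion, $S(F)=\frac1{2\pi i}\int_{(2\ell)}\widetilde F(z)\cL(z/\ell)\,dz$. Move
the contour to $\Re z=-1$ and replace $z$ by $-z$. Lemma \ref{lem:FE} and
\eqref{eq:reflect} give
$$
\Delta=S(F)+\frac1{2\pi i}\int_{(1)}\widetilde{F^*}(z)\,\rho(z/\ell)\,\bar\cL(z/\ell)\,dz .
$$

Fix a smooth function $V_2:\R\to[0,1]$ which is $1$ for $x\le0.339$ and $0$ for
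$x\ge0.34$. Move the last integral to $\Re z=j\ell$, with $j$ large and fixed, and expand
$\bar\cL$ in its Dirichlet series. On this line
$\widetilde{F^*}(z)\ll_{j,j'} X^{0.338j}|z|^{-j'}$ for every $j'$, while $\rho$ grows at
most polynomially, uniformly in $(a,b)$. Since $|\lambda(n)|\le\N n^{1/2}$, the terms with
$\N n>X^{0.339}$ contribute $O(X^{1-j/1000})$. So we may insert the factor
$V_2(\log\N n/\ell)$ with a negligible error, and then return to $\Re z=1$.

This replaces $\bar\cL(z/\ell)$ by $\overline{S(V_{2,z})}$, where
$V_{2,z}(x)=V_2(x)e^{-\bar zx}$. If $\rho(z/\ell)$ is also replaced by $\rho(0)$, the
integral becomes $\rho(0)\overline{S(F^*)}$. Hence, up to a negligible error,
$$
|\mathcal E|\le\int_{(1)}|\widetilde{F^*}(z)|\;|\rho(z/\ell)-\rho(0)|\;|S(V_{2,z})|\;|dz| .
$$
Lemma \ref{lem:mean} gives $\|S(V_{2,z})\|_2\ll|z|^7\ell^{-1/2}$. By lemma \ref{lem:FE}, the
factor $|\rho(z/\ell)-\rho(0)|$ is always $O(|z|)$, and is $O(\eta|z|^3)$ for typical pairs.
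Both bounds now follow from Minkowski's inequality.
\end{proof}

\section{Proof of theorem \ref{thm:upper}}\label{sec:upper}

We estimate $\E\,\Delta\bar\cA$ by treating the three terms of lemma \ref{lem:AFE} in turn.
Lemma \ref{lem:mean} with $(x_1,x_2)=(0.665,0.01)$, together with \eqref{eq:numbers}, gives
$$\Re\,\E\,S(F)\bar\cA\ \ge\ (0.0081+o(1))\,\frac{c_0}\ell .$$

About the root number we use only that $|\rho(0)|=1$. By Cauchy's inequality, lemma
\ref{lem:mean} with $x_1=x_2=0.34$, lemma \ref{lem:amp} and \eqref{eq:numbers},
$$
\big|\E\,\rho(0)\,\overline{S(F^*)}\,\bar\cA\,\big|\ \le\ \|S(F^*)\|_2\,\|\cA\|_2
\ \le\ \big(\sqrt{0.0033\cdot0.01}+o(1)\big)\frac{c_0}\ell
\ \le\ (0.0058+o(1))\,\frac{c_0}\ell .
$$

For the error term, lemmas \ref{lem:square}, \ref{lem:amp} and \ref{lem:AFE} give
$$
|\E\,\mathcal E\bar\cA|\ \le\
\|\mathcal E\,\one_{\text{typical}}\|_2\,\|\cA\|_2
+\|\mathcal E\|_2\,\|\cA\|_4\,\|\one_{\text{not typical}}\|_4
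\ =\ O\Big(\frac\eta\ell\Big)+O_\eta\big(X^{-\eta/50}\big).
$$
Fix $\eta$ sufficiently small. For all large $X$ we then have
\begin{equation}\label{eq:final}
\Re\,\E\,\Delta\bar\cA\ \ge\ \frac{c_0}{500\,\ell}.
\end{equation}

It remains to count. The convexity bound for $L(s,f_D)$, together with \eqref{eq:Lmod},
shows that $\cL(z/\ell)\ll X^{1/4+\ve}$ on the circle $|z|=1$. Hence
$\Delta\ll X^{1/4+\ve}$, and so $\Delta\bar\cA\ll X^{0.255+\ve}$ by lemma \ref{lem:amp}. By
\eqref{eq:final}, the number of pairs in the support of $\E$ with $\Delta\ne0$ is
$$\gg X^{5/6-0.255-\ve}\gg X^{0.578}.$$
The theorem follows from \eqref{eq:detect}. \qed

\section{Proof of theorems \ref{thm:forms} and \ref{thm:curves}}

Choose the ball $\cB$ in theorem \ref{thm:upper} so that $z_1^3/(z_2^2-z_1^3)$ takes no value
in $\mathcal Z$ on it. This quotient equals $a^3/D$ at the point $(a/X^{1/6},b/X^{1/4})$.
Theorems \ref{thm:vanish} and \ref{thm:upper} therefore provide $\gg X^{0.578}$ pairs for
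which $f_D$ is not self-dual and
$$1\le\ord_{s=1/2}L(s,f_D)\le2 .$$
For each of them, $E_D$ has rank at least $2$ and is not isogenous to its conjugate. By
\eqref{eq:double}, its analytic rank is $2$ or $4$.

We saw in \S\ref{sec:vanish} that two pairs give the same newform, or isogenous curves,
only if their values of $D$ agree modulo sixth powers. Fix a sixth-power-free
$D_0\in\cO$, and suppose that $b^2-a^3=D_0t^6$. There are $O(X^{1/6})$ choices for $t$ and
$O(X^{1/3})$ choices for $a$, and these determine $b$ up to sign. So each class modulo
sixth powers arises from $O(X^{1/2})$ pairs.

We thus obtain $\gg X^{0.078}\ge X^{1/13}$ distinct newforms, each of level $O(X)$, and as
many pairwise non-isogenous curves. Replacing $X$ by a small constant multiple of itself
gives both theorems. \qed

\end{document}
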